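\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\no}{\noindent}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nm}{\mathfrak{n}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\sO}{\widetilde{O}}

\begin{document}

\title[Composition in several variables]
{The composition of power series in several variables in softly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 68W30; Secondary: 13F25}

\begin{abstract}
We show that dense power series in any fixed number of variables can be
composed, over every field, in time linear in their size up to logarithmic
factors. For invertible maps the overhead is polynomial in the number of
variables.
\end{abstract}

\maketitle

\section{Introduction}

The fast composition of formal power series begins with the work of Brent and
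Kung \cite{bk78}, who obtained the first $n$ coefficients of $f(v(x))$ in
$O((n\log n)^{3/2})$ operations. In \cite{bk77} they took up the problem in
several variables: given power series $F,g_1,\dots,g_m$ in
$x=(x_1,\dots,x_m)$, with $g_j(0)=0$, compute
\begin{equation}\label{problem}
F\circ g=F(g_1(x),\dots,g_m(x)) \pmod{\mm^{n+1}},
\qquad \mm=(x_1,\dots,x_m).
\end{equation}
Each of these truncated series has
\[
N=\binom{m+n}{m}
\]
coefficients. For $m=2$ the algorithms of Brent and Kung use about $n^3$
operations, that is $N^{3/2}$, up to logarithmic factors. The product of two
such series, by contrast, can be found in softly linear time \cite{ls,hs}.

In one variable the exponent $3/2$ has since been lowered. Bernstein
\cite{bern} gave a softly linear algorithm in small characteristic. Kedlaya and
Umans \cite{ku} reached the exponent $1+o(1)$ over finite fields, counting bit
operations, and their method applies to \eqref{problem} for fixed $m$ as well.
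Over general fields Neiger, Salvy, Schost and Villard \cite{nssv} reached $1.43$
for composition modulo any polynomial, with a further improvement for generic
input in \cite{nssv2}. For power series in one variable the question was settled
by Kinoshita and Li \cite{kl}. Here is their result, in which $\M(n)$ is the cost
of multiplying two polynomials of degree $n$.

\begin{Thm}\label{thmkl}
Let $A$ be a commutative ring and let $f,v\in A[x]$ have degree at most $n$.
Then $f(v(x)) \bmod x^{n+1}$ can be computed with $O(\M(n)\log n)$ operations
in $A$.
\end{Thm}

The proof repeatedly halves the precision in $x$ while doubling the degree in an
auxiliary variable, so that the size of the data stays constant. This balance is
lost in several variables. Halving the precision in every $x_i$ requires a
product of $2^m$ conjugates, and this multiplies by $2^m$ the degree in each of
$m$ auxiliary variables. To our knowledge no softly linear bound for
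\eqref{problem} was known for any $m\ge 2$. The softly linear algorithm of
\cite{hl}, for the related problem of multipoint evaluation, does not count the
cost of a precomputation.

Our purpose is to supply such a bound. We prove in Theorem \ref{thmmain} that for
every fixed $m$, every field and every $g$, the composition \eqref{problem} can
be computed deterministically with
\begin{equation}\label{bound}
O(\M(n^m)\log n)
\end{equation}
field operations. For a finite field with $O(n)$ elements there is a further
factor $O(\log^2 n)$. Since the answer has about $n^m/m!$ coefficients, this is
optimal up to logarithms. When $g$ is invertible we compute $g^{-1}$ at the same
cost, and we allow $m$ to grow: Theorem \ref{thminv} gives the bound
$\sO(m^5N)$.

The invertible case follows by factoring $g$ into maps that change one variable
at a time. A singular map need not factor in this way, and most of the work goes
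into that case. We blow up the origin and move to a general point of the
exceptional divisor. There $g$ becomes, after a change of coordinates, triangular
up to $p$-th powers, where $p$ is the characteristic. The $p$-th powers are then
removed by a descent along the Frobenius map.

We count ring operations, inversions of units and, over a field, tests for zero.
Constants of the ground field may be used freely. As usual $\M$ is a bound valid
over all commutative rings, $\M(n)/n$ is nondecreasing and $\M(2n)=O(\M(n))$. We
may take $\M(n)=O(n\log n\log\log n)$ by \cite{ck}. The symbol $\sO$ hides a
fixed power of $\log n$, and $\log n$ is read as $1$ for $n\le 2$. By Kronecker
substitution, polynomials in a fixed number of variables with partial degrees
$n_1,n_2,\dots\geq 1$ can be multiplied in $O(\M(n_1n_2\cdots))$ operations.

\section{The direct image of a rational form}

We need Theorem \ref{thmkl} in a version that counts polynomial products, so we
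recall its proof. The algorithm is that of \cite{kl}, which builds on the Graeffe
iteration of Bostan and Mori \cite{bm}.

Let $\pi(x)=x^2$. Hubbard and Moll \cite{hm} compute the direct image of a
$1$-form under $\pi$ in terms of its Laurent series:
\begin{equation}\label{direct}
\pi_*\Bigl(\sum_k a_kx^k\,\frac{dx}{x}\Bigr)=\sum_k a_{2k}x^k\,\frac{dx}{x}.
\end{equation}
We take this as the definition of $\pi_*$ over any commutative ring. It preserves
the residue $a_0$.

\begin{Lem}\label{lemdirect}
Let $P,Q$ be power series in $x$, with $Q$ invertible. Define $P^+$ and $Q^+$ by
\[
Q(x)Q(-x)=Q^+(x^2),\qquad P(x)Q(-x)=P^-(x^2)+xP^+(x^2).
\]
Then for $e\geq 1$
\[
\pi_*\Bigl(\frac{P}{Q}\,\frac{dx}{x^{2e}}\Bigr)=\frac{P^+}{Q^+}\,\frac{dx}{x^{e}}.
\]
\end{Lem}

\begin{proof}
The form on the left is $x^{1-2e}\bigl(P^-(x^2)+xP^+(x^2)\bigr)/Q^+(x^2)$ times
$dx/x$. The even part of this coefficient is $x^{2-2e}P^+(x^2)/Q^+(x^2)$. Now
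apply \eqref{direct}.
\end{proof}

\begin{Lem}\label{lemone}
The composition in Theorem \ref{thmkl} can be computed with $O(\log n)$ products
of polynomials of degree $O(n)$ over $A$, and $O(n\log n)$ additions in $A$.
\end{Lem}

\begin{proof}
Let $L=2^\ell$ be the least power of $2$ exceeding $n$. For $w\in A[x]$ of degree
less than $L$ consider the form
\[
\frac{w(x)}{1-y\,v(x)}\,\frac{dx}{x^L},
\]
with coefficients in $A[[y]]$. Its residue is $\sum_k y^k\,[x^{L-1}](wv^k)$.
Apply Lemma \ref{lemdirect} repeatedly. After $j$ steps we have a form
$(P_j/Q_j)\,dx/x^{L/2^j}$ with the same residue. The polynomials $P_j$ and $Q_j$
have degree at most $2^j$ in $y$, and they are needed only modulo $x^{L/2^j}$.
Hence each step consists of two products of degree $O(n)$, after Kronecker
substitution. At the end the residue is $P_\ell(0,y)/Q_\ell(0,y)$. Since
$Q_\ell(0,0)=1$, Newton's iteration gives $1/Q_\ell(0,y) \bmod y^{n+1}$ with
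$O(\log n)$ products.

The $Q_j$ do not depend on $w$. Thus the linear map
\[
w\longmapsto\bigl([x^{L-1}](wv^k)\bigr)_{0\le k\le n}
\]
has been written as a composite of $\ell+1$ maps, each of which multiplies by a
known polynomial and keeps some of the coefficients. The transpose of such a map
pads with zeros, multiplies by the reversed polynomial and keeps some of the
coefficients. The transpose of the composite sends the coefficients of $f$ to
those of $f(v) \bmod x^L$, in reverse order.
\end{proof}

\section{Elementary maps}

Let $R$ be a commutative ring. A \emph{formal map} is an $m$-tuple
$g=(g_1,\dots,g_m)$ of series in $R[[x_1,\dots,x_m]]$ without constant term.
Composition of formal maps is associative, and is well defined modulo
$\mm^{n+1}$. For $v\in\mm$ we call
\[
E_i[v]=(x_1,\dots,x_{i-1},v,x_{i+1},\dots,x_m)
\]
an \emph{elementary map}. Let $A$ be the ring of polynomials over $R$ in the
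$m-1$ variables other than $x_i$, truncated above total degree $n$.

\begin{Lem}\label{lemprod}
Two polynomials of degree $O(n)$ over $A$ can be multiplied with

{\rm (a)} $O(\M(n^m))$ operations in $R$, if $m$ is fixed;

{\rm (b)} $\sO(m^3N)$ operations in $R$, uniformly in $m$, if $R$ contains a field
with more than $n$ elements.
\end{Lem}

\begin{proof}
Part (a) is Kronecker substitution. For (b) we follow \cite{ls,hs}, and may assume
$m\ge 2$. Fix distinct elements $t_0,\dots,t_n$ of the field. By \cite{hs},
polynomials of total degree at most $n$ in $k$ variables can be evaluated at, and
interpolated from, the $B=\binom{n+k}{k}$ points
\[
(t_{\alpha_1},\dots,t_{\alpha_k}),\qquad \alpha_1+\dots+\alpha_k\le n,
\]
with $\sO(kB)$ operations. Both maps are linear over the field, so this holds for
coefficients in $R$ as well.

Write an element of $A$ as $\sum_{e\le n}a_e$, with $a_e$ homogeneous of degree
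$e$, and represent it by $\sum_e s^ea_e(1,z)$, where $z$ stands for $k=m-2$
variables. This embeds $A$ in $R[z][s]/(s^{n+1})$, and every coefficient of an
element of the image has degree at most $n$ in $z$. Our product therefore reduces
to $O(n^2)$ evaluations and interpolations in $z$, and $B$ products of bivariate
polynomials of size $O(n^2)$. The cost is $\sO(mn^2B)$. Finally
\[
\frac{N}{B}=\frac{(n+m)(n+m-1)}{m(m-1)}\ge\frac{n^2}{m^2}. \qedhere
\]
\end{proof}

Call a computation \emph{fast} if it takes $O(\M(n^m)\log n)$ operations in case
(a) and $\sO(m^3N)$ operations in case (b).

\begin{Lem}\label{lemelem}
Let $v\in\mm$.

{\rm (a)} For any series $F$, the computation of $F\circ E_i[v]$ modulo
$\mm^{n+1}$ is fast.

{\rm (b)} If the coefficient of $x_i$ in $v$ is a unit, then $E_i[v]$ has an
inverse of the form $E_i[w]$, and the computation of $w$ modulo $\mm^{n+1}$ is
fast.
\end{Lem}

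\begin{proof}
The ring $A[x_i]/(x_i^{n+1})$ maps onto $R[x]/\mm^{n+1}$. Regard $F$ and $v$ as
polynomials in $x_i$ over $A$, compose them by Lemma \ref{lemone}, and reduce.
With Lemma \ref{lemprod} this proves (a).

For (b) we solve $v\circ E_i[w]=x_i$ by Newton's iteration, as in \cite{bk78}.
Start from $w=0$ and repeat
\[
w\longmapsto w-\frac{v\circ E_i[w]-x_i}{(\partial_iv)\circ E_i[w]}.
\]
The denominator is a unit. If the numerator lies in $\mm^k$, then by Taylor's
formula the next numerator lies in $\mm^{2k}$, so this step may be carried out
modulo $\mm^{2k}$. It takes two substitutions and $O(\log k)$ products. There are
$O(\log n)$ steps, and for fixed $m$ their costs decrease geometrically from the
last one. The limit satisfies $E_i[v]\circ E_i[w]=\mathrm{id}$. The coefficient of
$x_i$ in $w$ is a unit, so $E_i[w]$ has a right inverse too. Hence the two maps are
inverse to each other.
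\end{proof}

\section{The factorization of an invertible map}

An invertible map is locally a product of maps that change a single variable. This
is classical in calculus \cite[Theorem 10.7]{rudin}. The point here is that the
factors can be found quickly.

\begin{Thm}\label{thminv}
Let $F$ and $g$ be formal maps over $R$, and let $J$ be the Jacobian matrix of $g$
at the origin. Assume that the leading principal minors of $J$ are units, or that
$R$ is a field and $\det J\ne0$. Then $F\circ g$ and $g^{-1}$ can be computed
modulo $\mm^{n+1}$ with $O(\M(n^m)\log n)$ operations for fixed $m$. If $R$
contains a field with more than $n$ elements, they can be computed with
$\sO(m^5N)$ operations, uniformly in $m$.
\end{Thm}

\begin{proof}
Over a field, Gaussian elimination finds a permutation of the $g_j$ that makes the
leading principal minors nonzero. So we may assume that these minors
$\Delta_1,\dots,\Delta_m$ are units. Put $\Delta_0=1$ and $g^{(0)}=g$, and define
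\[
E_i=E_i\bigl[g_i^{(i-1)}\bigr],\qquad g^{(i)}=g^{(i-1)}\circ E_i^{-1}.
\]
We claim that $E_i$ is invertible and that the first $i$ components of $g^{(i)}$
are $x_1,\dots,x_i$. Assume this for all smaller indices. Then
\[
g=g^{(i-1)}\circ h,\qquad
h=E_{i-1}\circ\dots\circ E_1=(g_1,\dots,g_{i-1},x_i,\dots,x_m).
\]
The Jacobian matrix of $h$ vanishes in the rows after the $i$-th and the first $i$
columns. Hence the leading $i\times i$ block of $J$ is the product of the
corresponding blocks for $g^{(i-1)}$ and $h$. Taking determinants gives
$\Delta_i=\lambda\Delta_{i-1}$, where $\lambda$ is the coefficient of $x_i$ in
$g_i^{(i-1)}$. So $\lambda$ is a unit and Lemma \ref{lemelem} applies. Composition
with $E_i^{-1}$ fixes $x_1,\dots,x_{i-1}$ and turns $g_i^{(i-1)}$ into $x_i$. This
proves the claim.

It follows that
\[
g=E_m\circ\dots\circ E_1,\qquad g^{-1}=E_1^{-1}\circ\dots\circ E_m^{-1}.
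\]
Finding the factors, and composing $F$ or the identity with them in turn, takes
$O(m^2)$ fast computations.
\end{proof}

Strassen's device for avoiding divisions \cite{strassen} now gives a first bound
for singular maps.

\begin{Cor}\label{corring}
Let $g$ be any formal map over $R$. Then $F\circ g$ can be computed modulo
$\mm^{n+1}$ within $O(\M(n))$ times the bounds of Theorem \ref{thminv}.
\end{Cor}

\begin{proof}
Truncate $F$ above degree $n$, and work over $R[t]/(t^{n+1})$ with
$g_t=x+t(g-x)$. The minors of $g_t$ are congruent to $1$ modulo $t$, so Theorem
\ref{thminv} applies. Since $F\circ g_t$ has degree at most $n$ in $t$, we obtain
it exactly and may put $t=1$.
\end{proof}

\no
{\bf Example 1}. The map $g=(x_1+x_2^2,\;x_2+x_1^2)$ equals $E_2\circ E_1$, where
\[
E_1=(x_1+x_2^2,\;x_2),\qquad E_2=\bigl(x_1,\;x_2+(x_1-x_2^2)^2\bigr).
\]

\medskip

\no
{\bf Example 2}. Let $g=\Lambda x+\cdots$ be a formal map over a field, where
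$\Lambda$ is diagonal with nonzero entries $\lambda_i$, and suppose that
$\lambda^\alpha\ne\lambda_i$ for $2\le|\alpha|\le n$. The Poincar\'e linearization
of $g$ to order $n$ can be computed within the bounds of Theorem \ref{thminv}.
Indeed, suppose that $h^{-1}\circ g\circ h=\Lambda x+q$, with $q$ of order greater
than $k$. Put
\[
v_{i,\alpha}=\frac{q_{i,\alpha}}{\lambda^\alpha-\lambda_i},\qquad
k<|\alpha|\le\min(2k,n).
\]
Then $h\circ(x+v)$ linearizes $g$ to order $\min(2k,n)$. Each such doubling takes
$O(1)$ compositions and inversions at that order. The case $m=1$ is treated in
\cite{bt}.

\section{Normalization of a singular map}

In this section $m\ge2$ is fixed and $K$ is a field of characteristic $p\ge0$ with
more than $2^mmn$ elements. The components of $g$ are polynomials of degree at most
$n$ without constant term. The construction is in the spirit of local
monomialization \cite{cut}, but it uses only one blow-up.

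Let $\OO=K[[u_1,\dots,u_m]]$, with maximal ideal $\nm$. Write $s=u_1$ and
$z=(u_2,\dots,u_m)$. For $S\subset\{1,\dots,m\}$ put
\[
\OO_S=\{h\in\OO:\ \partial_ih=0\text{ for all }i\notin S\}.
\]
This is the ring of series in the $u_i$ with $i\in S$ and, if $p>0$, the $u_i^p$
with $i\notin S$. By the chain rule, $\OO_S$ is stable under composition with any
formal map that fixes the $u_i$ with $i\in S$.

Call a formal map $T$ \emph{normal} if there is an ordering
$\sigma_1,\dots,\sigma_m$ of the indices such that, with
$S_j=\{\sigma_1,\dots,\sigma_j\}$,
\begin{equation}\label{normal}
T_j=c_j+\gamma_j\,u_{\sigma_j}^{d_j},\qquad c_j,\gamma_j\in\OO_{S_{j-1}},
\end{equation}
where $d_j$ is a positive integer that is nonzero in $K$. The series $c_j$ is the
sum of the terms of $T_j$ killed by $\partial_{\sigma_j}$. So $c_j$ and $\gamma_j$
can be read off from $T_j$, and a truncation of a normal map is normal.

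For $a=(a_2,\dots,a_m)\in K^{m-1}$ let
\[
\beta_a=\bigl(s,\;s(a_2+u_2),\;\dots,\;s(a_m+u_m)\bigr).
\]
If $H$ is a polynomial with homogeneous parts $H_e$, then
\begin{equation}\label{blow}
H\circ\beta_a=\sum_e s^eH_e(1,a+z).
\end{equation}
We will make $G=g\circ\beta_a$ normal by a change of coordinates. Put
\[
\omega_0=1,\qquad \omega_j=dG_1\wedge\dots\wedge dG_j.
\]
After permuting the components of $g$, there is an $r\geq 0$ such that
\begin{equation}\label{rank}
\omega_r\ne0,\qquad \omega_r\wedge dG_j=0\quad(j>r).
\end{equation}
For $j\le r$ write $\omega_j=s^{e_j}\eta_j$, with $\eta_j$ not divisible by $s$.
Changing $a$ only translates $z$, so the permutation, $r$ and the $e_j$ do not
depend on $a$. Each $G_j$ has degree at most $n$ in $s$ and in $z$, and therefore
$e_j\le mn$.

Say that $\omega_j$ is \emph{good} if

(i) $\eta_j$ does not vanish at the origin, and

(ii) the pullback of $\eta_j$ to the hyperplane $s=0$ either is zero or does not
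vanish at the origin.

\no
Call an invertible formal map \emph{admissible} if its first component is $s$ times
a unit. Its inverse is then admissible too, and it induces an invertible map of the
hyperplane $s=0$. Consequently, composing $G$ with an admissible map preserves
\eqref{rank}, the exponents $e_j$ and the goodness of the $\omega_j$.

\begin{Lem}\label{lemgood}
With $O(\M(n^m)\log n)$ operations one can find the permutation, the number $r$, a
point $a$ for which $\omega_1,\dots,\omega_r$ are good, and the map $G$.
\end{Lem}

\begin{proof}
Take $a=0$ first. The coefficients of the wedge products are minors of a matrix of
fixed size, whose entries are polynomials of degree $O(n)$. They can be computed in
$O(\M(n^m))$ operations, and this gives the permutation, $r$ and the $\eta_j$.

Set $s=0$ in all the coefficients of $\eta_1,\dots,\eta_r$. We obtain fewer than
$2^m$ polynomials in $z$, of degree at most $mn$. Let $\Pi$ be the product of the
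nonzero ones. Any $a$ with $\Pi(a)\ne0$ gives (i) and (ii).

To find $a$, regard $\Pi$ as a polynomial in $u_3,\dots,u_m$ and pick a nonzero
coefficient. It is a polynomial in $u_2$ of degree at most $2^mmn$, so we can find a
point $a_2$ where it does not vanish with $O(n^2)$ operations. Substitute $a_2$ and
continue with the next variable. Finally, the translation of $z$ by $a$ amounts to
$O(n^{m-1})$ substitutions in one variable, to which Theorem \ref{thmkl} applies.
\end{proof}

\begin{Lem}\label{lemnormal}
Suppose that $\omega_1,\dots,\omega_r$ are good. Then there are invertible elementary
maps $E_1,\dots,E_r$ and a normal map $T$ such that
\[
G=T\circ E_r\circ\dots\circ E_1.
\]
They can be computed modulo $\nm^{2n+1}$, together with the $\sigma_j$ and $d_j$, in
$O(\M(n^m)\log n)$ operations.
\end{Lem}

\begin{proof}
We first work with exact power series. At step $j\le r$ we choose $\sigma_j$ and an
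admissible elementary map $E_j$ in the variable $u_{\sigma_j}$, and we replace $G$ by
$G\circ E_j^{-1}$. Suppose that $G_1,\dots,G_{j-1}$ already have the form
\eqref{normal}, and let $S=S_{j-1}$. Their differentials involve only the $du_i$ with
$i\in S$. So $\omega_{j-1}$ is a multiple of the product $du_S$ of these $du_i$. By
(i) the multiplier is $s^{e_{j-1}}$ times a unit $U$. Hence
\begin{equation}\label{step}
\omega_j=s^{e_{j-1}}\,U\,du_S\wedge\sum_{i\notin S}\partial_iG_j\,du_i.
\end{equation}
Let $c$ be the sum of those terms of $G_j$ that lie in $\OO_S$. Since $\omega_j\ne0$
we have $G_j\ne c$, and we write
\[
G_j=c+s^bW,\qquad s\nmid W.
\]

\smallskip
\no
\emph{Case 1: $s^b\notin\OO_S$.} This means that $1\notin S$ and $b\ne0$ in $K$. Then
\[
\partial_1G_j=s^{b-1}(bW+s\,\partial_1W),
\]
while the other derivatives in \eqref{step} are divisible by $s^b$. Therefore
$e_j=e_{j-1}+b-1$, and (i) gives $W(0)\ne0$. As $b$ is invertible, $W/W(0)$ has a
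$b$-th root $V$ with $V(0)=1$. Take $\sigma_j=1$ and $E_j=E_1[sV]$. Then
\[
G_j\circ E_j^{-1}=c\circ E_j^{-1}+W(0)\,s^b.
\]

\smallskip
\no
\emph{Case 2: $s^b\in\OO_S$.} Now $\partial_iG_j=s^b\partial_iW$ for $i\notin S$. No
term of $W$ lies in $\OO_S$; in particular $W(0)=0$. Since $s\nmid W$, some term of
$W$ is free of $s$. That term is not killed by $\partial_i$ for some $i\notin S$, and
necessarily $i\ne1$. Thus
\begin{equation}\label{nonzero}
s\nmid\partial_iW\quad\text{for some }i\notin S\cup\{1\}.
\end{equation}
It follows that $e_j=e_{j-1}+b$ and
\[
\eta_j=U\,du_S\wedge\sum_{i\notin S}\partial_iW\,du_i.
\]
We claim that $\partial_iW(0)\ne0$ for some $i\notin S\cup\{1\}$. If $1\in S$, this is
(i). If $1\notin S$, then \eqref{nonzero} shows that the pullback of $\eta_j$ to $s=0$
is not zero, and the claim follows from (ii). For such an $i$ take $\sigma_j=i$ and
$E_j=E_i[W]$. Then
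\[
G_j\circ E_j^{-1}=c\circ E_j^{-1}+s^bu_i.
\]

\smallskip
In both cases $E_j$ is admissible and fixes the $u_i$ with $i\in S$. So composition
with $E_j^{-1}$ preserves each of the rings $\OO_{S_0},\dots,\OO_{S_{j-1}}$. The new
$G_1,\dots,G_j$ therefore have the form \eqref{normal}, and the step is complete.

After $r$ steps $\omega_r$ is a nonzero multiple of $du_{S_r}$. By \eqref{rank} the
remaining components lie in $\OO_{S_r}$. Order the remaining indices arbitrarily, and
take $\gamma_j=0$ and $d_j=1$ for $j>r$. The resulting map $T$ is normal.

It remains to bound the precision. Dividing by $s^b$ lowers by $b$ the total degree
up to which our series are known, and no other operation lowers it. Case 1 occurs at
most once, so the values of $b$ add up to at most $e_r+1\le mn+1$. If we start with
all terms of degree at most $(m+2)n+1$, then every series is known at least up to
degree $2n$. At each step $G_j-c$ is known at least up to degree $2n+b$, and it
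contains the term $s^b$ in Case 1 and the term $s^bu_{\sigma_j}$ in Case 2. So the
truncated data determine $b$, the case and a valid choice of $\sigma_j$.

Each step uses one inversion and $m$ substitutions from Lemma \ref{lemelem}, at
precision $O(n)$. The root $V$ comes from Newton's iteration for $V^b=W/W(0)$, which
takes $O(\log b)$ products at each doubled precision. All of this is within the stated
bound.
\end{proof}

\no
{\bf Example 3}. Let $g=(x_1^2,\;x_1x_2+x_2^3)$, with $p\ne2$, and take $a=0$. Then
\[
G=\bigl(s^2,\;s^2(u_2+su_2^3)\bigr)=(s^2,\;s^2u_2)\circ E_2[u_2+su_2^3].
\]

\medskip

\no
{\bf Example 4}. Let $p>0$ and $g=(x_1,\;x_3^p+x_1^px_2,\;x_2^p+x_1^px_3)$. For $a=0$
the map
\[
G=\bigl(s,\;s^pu_3^p+s^{p+1}u_2,\;s^pu_2^p+s^{p+1}u_3\bigr)
\]
is already normal. It is not triangular in any order of the variables, since each of
its last two components involves both $u_2$ and $u_3$.

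\section{The composition of arbitrary maps}

Example 4 shows that in positive characteristic a normal map still needs to be dealt
with. We use the splitting of exponents modulo $p$ that Bernstein \cite{bern}
introduced in one variable. His way of recombining the pieces would cost a power of
$p$. The form \eqref{normal} allows us to recombine them at the cost of a factor
$\log p$.

\begin{Lem}\label{lemfrob}
Let $T$ be a normal map and $F$ a power series. For fixed $m$ and $\nu\ge1$, the
series $F\circ T$ can be computed modulo $\nm^{\nu+1}$ with $O(\M(\nu^m)\log\nu)$
operations.
\end{Lem}

\begin{proof}
Renumber the variables so that $\sigma_j=j$, and write $\OO_j$ for $\OO_{S_j}$.

Suppose first that $p=0$ or $p>\nu$. Modulo $\nm^{\nu+1}$ the series $T_j$ involves
only $u_1,\dots,u_j$. Hence
\[
T\equiv E_1[T_1]\circ E_2[T_2]\circ\dots\circ E_m[T_m],
\]
and we apply Lemma \ref{lemelem}(a) $m$ times. That lemma does not require the
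factors to be invertible.

Now let $0<p\le\nu$. Write
\[
F(y)=\sum_{\alpha\in\{0,\dots,p-1\}^m}y^\alpha F_\alpha(y_1^p,\dots,y_m^p).
\]
Let $\widetilde T$ be obtained from $T$ by raising each coefficient to the $p$-th
power. It is normal, and $T_j^p=\widetilde T_j(u_1^p,\dots,u_m^p)$. Therefore
\[
F\circ T=H_0(T_1,\dots,T_m),\qquad
H_0(y)=\sum_\alpha y^\alpha\,(F_\alpha\circ\widetilde T)(u_1^p,\dots,u_m^p).
\]
The $p^m$ series $F_\alpha\circ\widetilde T$ are needed only up to degree
$\lfloor\nu/p\rfloor$, and we compute them recursively. This gives $H_0$, a polynomial
over $\OO_0$ of degree less than $p$ in each $y_j$.

Define $H_j\in\OO_j[y_{j+1},\dots,y_m]$ by substituting $y_j=T_j$ in $H_{j-1}$, so that
$H_m=F\circ T$. Let $A_{j-1}$ be the image of $\OO_{j-1}$ in $\OO/\nm^{\nu+1}$. Its
elements are polynomials of degree at most $\nu$ in $u_1,\dots,u_{j-1}$ and of degree
at most $\nu/p$ in $u_j^p,\dots,u_m^p$. Regard $H_{j-1}$ as a list of $p^{m-j}$
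polynomials $f\in A_{j-1}[y_j]$ of degree less than $p$. For each of them compute
\[
f(c_j+\gamma_jX)\in A_{j-1}[X]
\]
by Lemma \ref{lemone}. Nothing is lost by truncation in $X$, because this polynomial
has degree less than $p$. Then put $X=u_j^{d_j}$, which only moves coefficients.

Lemma \ref{lemone} calls for $O(\log p)$ products of polynomials of degree $O(p)$ over
$A_{j-1}$. After Kronecker substitution each has size
\[
O\bigl(p\,\nu^{j-1}(\nu/p)^{m-j+1}\bigr)=O\bigl(\nu^m/p^{m-j}\bigr).
\]
So the passage from $H_{j-1}$ to $H_j$ costs $O(\M(\nu^m)\log p)$, and so does the
computation of $\widetilde T$. The total cost $C(\nu)$ satisfies
\[
C(\nu)\le p^m\,C(\lfloor\nu/p\rfloor)+O(\M(\nu^m)\log p).
\]
At depth $k$ there are $p^{km}$ problems, of precision $\nu_k=\lfloor\nu/p^k\rfloor\ge1$,
and $p^{km}\M(\nu_k^m)\le\M(\nu^m)$. There are at most $\log\nu/\log p$ levels before
$\nu_k<p$, and each costs $O(\M(\nu^m)\log p)$. By the first part of the proof, the last
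level costs $O(\M(\nu^m)\log\nu)$.
\end{proof}

We can now prove the main result.

\begin{Thm}\label{thmmain}
Fix $m$, and let $K$ be any field. Let $F,g_1,\dots,g_m\in K[[x_1,\dots,x_m]]$, with
$g_j(0)=0$. If $K$ has more than $2^mmn$ elements, then $F\circ g$ can be computed modulo
$\mm^{n+1}$ with $O(\M(n^m)\log n)$ operations in $K$. Otherwise it can be computed with
$O(\M(n^m)\log^3n)$ operations.
\end{Thm}

\begin{proof}
For $m=1$ this is Theorem \ref{thmkl}, so let $m\ge2$. A field that is too small can be
replaced by an extension of degree $O(\log n)$, in which an operation costs $O(\log^2n)$
operations in $K$. So we may assume that $K$ has more than $2^mmn$ elements.

Truncate $F$ and $g$ above degree $n$, and let $H$ be the polynomial $F\circ g$. Apply Lemma
\ref{lemgood}, permuting the variables of $F$ along with the components of $g$, and then Lemma
\ref{lemnormal}. We get
\[
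H\circ\beta_a=(F\circ T)\circ E_r\circ\dots\circ E_1.
\]
Compute $F\circ T$ modulo $\nm^{2n+1}$ by Lemma \ref{lemfrob}, and compose it with
$E_r,\dots,E_1$ in turn by Lemma \ref{lemelem}. For $e\le n$ the term $s^eH_e(1,a+z)$ of
\eqref{blow} has total degree at most $2n$, so it is now known exactly. Translating $z$ by
$-a$, as in Lemma \ref{lemgood}, and homogenizing gives $H_0,\dots,H_n$. Their sum is
$F\circ g$ modulo $\mm^{n+1}$.
\end{proof}

The two approaches together give an almost linear bound for all $m$ and $n$ at once.

\begin{Cor}\label{corall}
For every $\varepsilon>0$, the composition \eqref{problem} can be computed over any field
with $O(m^6N^{1+\varepsilon})$ operations, where the implied constant depends only on
$\varepsilon$.
\end{Cor}

\begin{proof}
For $m\le2/\varepsilon$ use Theorem \ref{thmmain}. For larger $m$ use Corollary \ref{corring},
after a field extension of degree $O(\log n)$ if necessary. Its cost is $\sO(m^5nN)$. From
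$N\ge(n/m)^m$ we get $n\le mN^{1/m}\le mN^{\varepsilon/2}$, and the logarithms are
$O(N^{\varepsilon/2})$ because $n\le N$.
\end{proof}

\no
{\bf Note}. If $F$ has $k$ variables and the $g_j$ have $m$, then adding unused variables or
zero components gives the cost $\sO(n^{\max(k,m)})$ for fixed $k$ and $m$. Two refinements are
not obtained here. The normalization of a singular map uses divisions and tests for zero, so
over a general ring we have only the bound $\sO(n^{m+1})$ of Corollary \ref{corring} for such
maps. Also, the constant in Theorem \ref{thmmain} grows at least exponentially with $m$, and we
do not know whether the uniform bound $m^{O(1)}\sO(N)$ extends from invertible maps to all maps.

\begin{thebibliography}{99}

\bibitem{bern}
D. J. Bernstein, \emph{Composing power series over a finite ring in essentially linear time},
J. Symbolic Comput. \textbf{26} (1998), 339--341.

\bibitem{bm}
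A. Bostan and R. Mori, \emph{A simple and fast algorithm for computing the $N$-th term of a
linearly recurrent sequence}, Symposium on Simplicity in Algorithms, SIAM, 2021, 118--132.

\bibitem{bk77}
R. P. Brent and H. T. Kung, \emph{Fast algorithms for composition and reversion of multivariate
power series}, Proceedings of a Conference on Theoretical Computer Science, University of
Waterloo, 1977, 149--158.

\bibitem{bk78}
R. P. Brent and H. T. Kung, \emph{Fast algorithms for manipulating formal power series},
J. ACM \textbf{25} (1978), 581--595.

\bibitem{bt}
R. P. Brent and J. F. Traub, \emph{On the complexity of composition and generalized composition
of power series}, SIAM J. Comput. \textbf{9} (1980), 54--66.

\bibitem{ck}
D. G. Cantor and E. Kaltofen, \emph{On fast multiplication of polynomials over arbitrary
algebras}, Acta Inform. \textbf{28} (1991), 693--701.

\bibitem{cut}
S. D. Cutkosky, \emph{Local monomialization and factorization of morphisms},
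Ast\'erisque \textbf{260} (1999).

\bibitem{hl}
J. van der Hoeven and G. Lecerf, \emph{Amortized multi-point evaluation of multivariate
polynomials}, J. Complexity \textbf{74} (2023), 101693.

\bibitem{hs}
J. van der Hoeven and \'E. Schost, \emph{Multi-point evaluation in higher dimensions},
Appl. Algebra Engrg. Comm. Comput. \textbf{24} (2013), 37--52.

\bibitem{hm}
J. Hubbard and V. Moll, \emph{A geometric view of the rational Landen transformations},
Bull. London Math. Soc. \textbf{35} (2003), 293--301.

\bibitem{ku}
K. S. Kedlaya and C. Umans, \emph{Fast polynomial factorization and modular composition},
SIAM J. Comput. \textbf{40} (2011), 1767--1802.

\bibitem{kl}
Y. Kinoshita and B. Li, \emph{Power series composition in near-linear time},
Proceedings of FOCS 2024; arXiv:2404.05177.

\bibitem{ls}
G. Lecerf and \'E. Schost, \emph{Fast multivariate power series multiplication in
characteristic zero}, SADIO Electronic Journal \textbf{5} (2003), 1--10.

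\bibitem{nssv}
V. Neiger, B. Salvy, \'E. Schost and G. Villard, \emph{Faster modular composition},
J. ACM \textbf{71} (2024); arXiv:2110.08354.

\bibitem{nssv2}
V. Neiger, B. Salvy, \'E. Schost and G. Villard, \emph{Faster modular composition using two
relation matrices}, arXiv:2601.17422.

\bibitem{rudin}
W. Rudin, \emph{Principles of Mathematical Analysis}, 3rd ed., McGraw-Hill, 1976.

\bibitem{strassen}
V. Strassen, \emph{Vermeidung von Divisionen}, J. Reine Angew. Math. \textbf{264} (1973),
184--202.

\end{thebibliography}

\end{document}
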